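\documentclass{amsart}
\usepackage[hmargin=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand\R{{\mathbb R}}
\def\EE{{\mathcal E}}
\def\HH{{\mathcal H}}
\def\LL{{\mathcal L}}
\def\OO{{\mathcal O}}
\def\TT{{\mathcal T}}
\def\VV{{\mathcal V}}
\def\WW{{\mathcal W}}
\def\eps{{\varepsilon}}
\def\vv{{\langle v\rangle}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\numberwithin{equation}{section}

\title[Shock profiles with kinetic electrons]{Existence of shock profiles of arbitrary strength in a plasma with kinetic ions and kinetic electrons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct shock profiles for the multi-species Vlasov--Poisson--Boltzmann system at any Mach number larger than one, when the Debye length is small compared with the mean free path. All the species are kinetic, with arbitrary masses and arbitrary nonzero charges, and no Boltzmann relation is assumed for the electrons. The proof combines a bound on the electric stress, moment estimates in the mass variable and a topological degree argument in long slabs.
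\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The multi-species VPB system}
This paper deals with the inner structure of a plane shock wave in a fully ionized plasma. The plasma is made of $S\ge2$ species, with masses $m_s>0$ and charges $q_s\ne0$. In the frame of the shock, the distributions $f_s=f_s(x,v)\ge0$ and the electric field $E=E(x)$ solve the Vlasov--Poisson--Boltzmann (VPB) system
\begin{equation}\label{VPB}
v_1\partial_xf_s+\frac{q_s}{m_s}E\,\partial_{v_1}f_s=Q_s(f),\qquad \eps E'=\sum_sq_s\rho_s .
\end{equation}
Here $x\in\R$, $v=(v_1,v_\perp)\in\R^3$, $\rho_s:=\int f_s\,dv$, and $\eps>0$ is proportional to the square of the Debye length. The collisions are those of hard spheres:
$$
Q_s(f):=\sum_r\kappa_{sr}\int_{\R^3}\int_{\mathbb S^2}|w|\,(f_s'f_{r*}'-f_sf_{r*})\,d\sigma\,dv_*,\qquad w:=v-v_*,
$$
where $\kappa_{sr}=\kappa_{rs}>0$ and $d\sigma$ is the uniform probability measure. Stars and primes denote evaluation at $v_*$ and at
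$$
v':=\frac{m_sv+m_rv_*+m_r|w|\sigma}{m_s+m_r},\qquad v'_*:=\frac{m_sv+m_rv_*-m_s|w|\sigma}{m_s+m_r}.
$$
The map $T:(v,v_*,\sigma)\mapsto(v',v'_*,w/|w|)$ is a measure preserving involution, which gives the weak form
\begin{equation}\label{weakQ}
\langle Q_s(f),\psi\rangle=\sum_r\kappa_{sr}\iiint|w|f_sf_{r*}\,(\psi(v')-\psi(v))\,d\sigma\,dv_*\,dv .
\end{equation}
We use the notation
$$
F:=\sum_sf_s,\quad \rho:=\int F,\quad N_k:=\int|v|^kF,\quad \Pi_s:=m_s\int v_1^2f_s,\quad \Pi:=\sum_s\Pi_s,
$$
and $\vv:=(1+|v|^2)^{1/2}$. Formally, the flux vector $\Phi:=(j_1,\dots,j_S,P,\EE)$ does not depend on $x$, where
$$
j_s:=\int v_1f_s,\qquad P:=\Pi-\frac\eps2E^2,\qquad \EE:=\sum_s\frac{m_s}2\int v_1|v|^2f_s .
$$

By a Maxwellian we mean a family $M=(M_s)$ with a common velocity and temperature,
$$
M_s=\rho_s\Bigl(\frac{m_s}{2\pi\theta}\Bigr)^{3/2}\exp\Bigl(-\frac{m_s|v-ue_1|^2}{2\theta}\Bigr),
$$
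and its fluxes are always computed with $E=0$. We fix an upstream Maxwellian $M^-$, with parameters $\rho_s^-,u^-,\theta^->0$ and flux $\Phi^-$, which is neutral and supersonic:
\begin{equation}\label{super}
\sum_sq_s\rho_s^-=0,\qquad {\rm Ma}^2:=\frac{3(u^-)^2\sum_sm_s\rho_s^-}{5\rho^-\theta^-}>1 .
\end{equation}
By the Rankine--Hugoniot relations of a monatomic gas, exactly one other Maxwellian $M^+$ has flux $\Phi^-$. It satisfies
\begin{equation}\label{RH}
\frac{\rho_s^+}{\rho_s^-}=\frac{u^-}{u^+}=\frac{4\,{\rm Ma}^2}{{\rm Ma}^2+3},\qquad \frac{(\theta^+)^{3/2}}{\rho^+}>\frac{(\theta^-)^{3/2}}{\rho^-}.
\end{equation}

\subsection{Main result}

\begin{theo}\label{theo:main}
Let $M^-$ satisfy \eqref{super}. There are $\eps_0,C>0$, depending only on $M^-$ and on the $m_s,q_s,\kappa_{sr}$, such that for every $\eps\in(0,\eps_0]$ the system \eqref{VPB} has a solution $(f,E)$ on $\R$ with $f_s\ge0$, $\Phi\equiv\Phi^-$, $\eps E^2\le C$ and
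\begin{equation}\label{limits}
\lim_{y\to\pm\infty}\Bigl(|E(y)|+\sum_s\int_{y-1}^y\int_{\R^3}|f_s-M_s^\pm|\,\vv^3\,dv\,dx\Bigr)=0 .
\end{equation}
\end{theo}

Solutions are meant in the sense of distributions, without renormalization, see Definition~\ref{def:sol}. By the bound on $E$, the net charge of any interval is $O(\sqrt\eps)$. Small $\eps$ is the usual regime of collisional plasmas, where the Debye length is much shorter than the mean free path. The threshold $\eps_0$ depends on the Mach number. We do not treat large $\eps$, uniqueness or stability.

The structure of a shock in a plasma of ions and electrons was studied with two-fluid equations by Jukes \cite{Ju} and by Jaffrin and Probstein \cite{JP}. Kinetic profiles of small amplitude were constructed for the Boltzmann equation in \cite{NT,CN,LY,MZ}, for long range interactions in \cite{ABN,Wy}, and recently for a binary neutral mixture in \cite{DLZ}. For two species with equal masses and opposite charges, a weak Boltzmann shock gives a VPB profile with $E=0$, whose stability is studied in \cite{LWYZ}. Weak shocks with a nonzero field have been obtained for fluid ions and Boltzmann electrons \cite{DLiuZ,DuLi,LiYu}. All these constructions are perturbations of a constant state. The large amplitude question for kinetic equations is discussed in \cite{Zu} under the name of the structure problem.

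A specific obstacle appears when both signs of charge are kinetic. The electric stress enters $P$ with a minus sign, so the momentum flux does not bound the pressure $\Pi$. If the electrons obey a Boltzmann relation, the Poisson equation has a maximum principle which bounds the potential, the field and the local mass. Here there is no such principle, and the friction between species could in principle sustain a strong double layer. We show that this friction is negligible wherever $\eps E^2$ is large. Each partial pressure is then almost monotone, and this bounds $\Pi$.

The paper is organized as follows. Section~\ref{sec:apriori} contains the a priori estimates, written for a truncated problem in a slab. Section~\ref{sec:point} describes, at fixed $x$, the limits of distributions with bounded entropy production. Section~\ref{sec:stab} defines the solutions and proves a stability result. In Section~\ref{sec:proof} we increase the density injected at the right end of the slab. A degree argument shows that at some point the shock enters the left half of the slab, and we pass to the limit around its position.

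Several tools are classical. The momentum flux and the entropy production are used as a priori bounds for steady slab problems in \cite{ACI,AN}, and the entropy flux is used for half-space problems in \cite{BGS}. The moment estimate is of Povzner type \cite{Pov}, and inequality \eqref{DL} below comes from \cite{DL}. The iteration of the gain term goes back to Carleman \cite{Car}, see also \cite{Abr}. Topological methods for fluid shock profiles were developed by Conley and Smoller \cite{CS}.

\section{A priori estimates}\label{sec:apriori}

For small $\eta>0$ we set $L:=\eta^{-1/2}$ and $R:=\eta^{-2}$. We define $Q_s^\eta$ by inserting in $Q_s$ the indicator function $\chi$ of the set
$$
m_s|v|^2+m_r|v_*|^2\le 2R^2\max_tm_t .
$$
It is invariant under $T$ and equals $1$ when $|v|,|v_*|\le R$. We also introduce the mass preserving operators
$$
\LL_sg:={\rm div}_v\Bigl(M_s^-\nabla_v\frac g{M_s^-}\Bigr)+\vv^2\bigl(c_s[g]M_s^--g\bigr),\qquad c_s[g]:=\frac{\int\vv^2g}{\int\vv^2M_s^-}.
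$$
Given $A\ge1$, the truncated problem on $(-L,L)$ is
\begin{equation}\label{trunc}
\left\{\begin{aligned}
&v_1\partial_xf_s+\frac{q_s}{m_s}E\,\partial_{v_1}f_s=a\,Q^\eta_s(f)+\eta\LL_sf_s,\qquad a:=\frac1{1+\eta\rho},\\
&\eps E'=\sum_sq_s\rho_s,\qquad E(-L)=0,\qquad \sum_sq_sj_s=0,\\
&f_s(-L,v)=e^{-q_sb}M_s^-\ \text{ for }v_1>0,\qquad f_s(L,v)=AM_s^-\ \text{ for }v_1<0 .
\end{aligned}\right.
\end{equation}
Each $j_s$ is constant in $x$. The number $b$ is an additional unknown, which balances the condition of zero current. We consider nonnegative solutions which are even in $v_\perp$ and belong to the space $\WW$ of Section~\ref{sec:linear}, where the computations below are justified.

With $H(g|M):=g\log(g/M)-g+M$, we define the relative entropy flux
$$
\HH:=\sum_s\int v_1H(f_s|M_s^-)\,dv+\frac{u^-}{2\theta^-}\,\eps E^2
$$
and the entropy productions
\begin{align*}
D_\eta&:=\frac14\sum_{s,r}\kappa_{sr}\iiint\chi\,|w|\,(f'_sf'_{r*}-f_sf_{r*})\log\frac{f'_sf'_{r*}}{f_sf_{r*}},\\
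d&:=aD_\eta+\eta\sum_s\int\Bigl\{f_s\Bigl|\nabla_v\log\frac{f_s}{M_s^-}\Bigr|^2+\vv^2(f_s-c_s[f_s]M_s^-)\log\frac{f_s}{c_s[f_s]M_s^-}\Bigr\}.
\end{align*}

\begin{prop}\label{prop:entropy}
Any solution of \eqref{trunc} satisfies $\HH'=-d$ and
$$
\HH(-L)\le\sum_sj_s^-(1-e^{-q_sb})\le0,\qquad \HH(L)\ge\frac{u^-}{2\theta^-}\eps E(L)^2-C_0(A\log A-A+1),
$$
where $C_0$ depends only on $M^-$. The sum in the first inequality vanishes only for $b=0$.
\end{prop}

\begin{proof}
We multiply the equation by $\log(f_s/M_s^-)$, integrate in $v$ and sum. The right-hand side gives $-d$. The force term, moved to the right, gives
$$
\frac E{\theta^-}\sum_sq_s(j_s-u^-\rho_s)=-\frac{u^-}{\theta^-}\eps EE'.
$$
Hence $\HH'=-d$. Since the current and $E(-L)$ vanish,
$$
\HH(-L)=\sum_s\int v_1H(f_s|e^{-q_sb}M_s^-)+\sum_sj_s^-(1-e^{-q_sb}).
$$
Only negative $v_1$ contribute to the first sum. For the second we use $1-e^{-t}\le t$ and $\sum q_sj_s^-=0$. At $x=L$ we discard the contribution of $v_1>0$.
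\end{proof}

We now fix three constants $\delta$, $A_*$ and $K$, none of which depends on $\eps$ or $\eta$. For a Maxwellian $M$ with parameters $\rho_s^-(1+\xi_s)$, $u^-+\upsilon$ and $\theta^-(1+\vartheta)$, the function $\HH(M)$ equals, up to cubic terms,
$$
\frac12\sum_s\rho_s^-\Bigl\{u^-\Bigl(\xi_s^2+\frac{m_s\upsilon^2}{\theta^-}+\frac32\vartheta^2\Bigr)+2\upsilon(\xi_s+\vartheta)\Bigr\}.
$$
Minimizing in $\xi_s$ and $\vartheta$ shows that this form is positive definite exactly when ${\rm Ma}>1$. Moreover, with $p:=\rho^-\theta^-$,
$$
2\EE^-\sum_sm_sj_s^--(P^-)^2=p^2(5\,{\rm Ma}^2-1)>0 .
$$
A Maxwellian depends continuously on its flux and its total density. We may therefore fix $0<\delta<\min(1,\rho^+-\rho^-)$ such that:
\begin{itemize}
\item[(a)] if $|\Phi-\Phi^-|\le\delta$, each component of $\Phi$ is at least half that of $\Phi^-$, and $2\EE\sum m_sj_s>P^2$;
\item[(b)] $M^-$ is the only Maxwellian with $|\Phi-\Phi^-|\le\delta$, $|\rho-\rho^-|\le\delta$ and $\HH\le0$.
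\end{itemize}
Next we fix $A_*>1$ such that
\begin{equation}\label{Astar}
A_*\,m_s\int_{v_1<0}v_1^2M_s^->P^-+3\quad\text{for every }s .
\end{equation}
By Proposition~\ref{prop:entropy}, there is $K_0\ge1$ such that, for $1\le A\le A_*$,
\begin{equation}\label{Dbound}
-K_0\le\HH\le0,\qquad\int_{-L}^Ld\,dx\le K_0,\qquad\frac\eps2E(L)^2\le K_0 .
\end{equation}
We finally set $K:=2P^-+K_0+6$.

\begin{definition}
A solution of \eqref{trunc} is \emph{admissible} if $1\le A\le A_*$ and if $|\Phi-\Phi^-|\le\delta$ and $\eps E^2/2\le K$ on $[-L,L]$.
\end{definition}

For an admissible solution, $\Pi\le P^-+1+K$. Thus $\rho_s\ge m_sj_s^2/\Pi\ge c$ and $a\rho\ge c$. The bound on $\Pi(-L)$ also bounds $|b|$, because charges of both signs are present. From the identity
$$
\int v_1f_s\,\partial_{v_1}\log\frac{f_s}{M_s^-}=-\rho_s+\frac{\Pi_s-m_su^-j_s}{\theta^-}
$$
and the Cauchy--Schwarz inequality, we get
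\begin{equation}\label{rho2}
\eta\rho^2\le C(d+\eta).
\end{equation}

We write $d\Xi:=\sum_{s,r}\kappa_{sr}\chi f_sf_{r*}\,dv\,dv_*$. This measure is invariant under $v_{*\perp}\mapsto-v_{*\perp}$, and the mean of $|w|$ and of its reflected value is at least
\begin{equation}\label{reflect}
c\,(|v_\perp|+|v_{*\perp}|+|w_1|).
\end{equation}
We often use that, under $d\sigma$, each component of $v'$ or $v'_*$ is uniformly distributed on an interval of length comparable to $|w|$. We also use
\begin{equation}\label{DL}
X\le\lambda Y+\frac{(X-Y)\log(X/Y)}{\log\lambda},\qquad X,Y\ge0,\ \lambda>1 .
\end{equation}
A first consequence is
\begin{equation}\label{small}
\int|w|\min(1,|w|)\,d\Xi\le C\Bigl(\lambda\rho+\frac{D_\eta}{\log\lambda}\Bigr),\qquad\lambda>1 .
\end{equation}
Indeed, insert the factor $2\int{\bf 1}_{|\sigma_1|\ge1/2}\,d\sigma=1$ and apply \eqref{DL} to $X=f_sf_{r*}$, $Y=f'_sf'_{r*}$. In the first term, the change of variables $T$ turns the condition on $\sigma$ into $|w|\le2|w_1|$, and $\int w_1^2\,d\Xi\le C\rho\Pi$.

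\begin{prop}\label{prop:moments}
Fix $\eps>0$. For small $\eta$, admissible solutions satisfy
\begin{equation}\label{moments}
\int_I(\rho+N_5)\,dx\le C_\eps
\end{equation}
on every interval $I\subset(-L,L)$ of length one. Moreover, the supremum being taken over these intervals and solutions,
\begin{equation}\label{equi}
\lim_{\Lambda\to\infty}\ \limsup_{\eta\to0}\ \sup\int_{I\cap\{\rho>\Lambda\}}\rho\,dx=0 .
\end{equation}
\end{prop}

\begin{proof}
In this proof the constants may depend on $\eps$.

\smallskip\noindent{\sl Step 1. A Povzner inequality.}
Let $V:=|v|+|v_*|$, $e:=m_s|v|^2$ and $e_*:=m_r|v_*|^2$. The function $\int e'e'_*\,d\sigma$ is continuous, homogeneous of degree $4$ and positive for $V>0$. It is thus at least $cV^4$. By conservation of energy,
$$
\sum_s\langle Q_s^\eta,e^2\rangle=\int|w|\Bigl(ee_*-\int e'e'_*\,d\sigma\Bigr)d\Xi\le C\int_{|v|\le|v_*|}V^3|v|^2\,d\Xi-c\int|w|V^4\,d\Xi .
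$$
Set $\ell:=\min(|v_1|,|v_{*1}|)$. The bracket in \eqref{reflect} is at least $V-2\ell$. Since $2\ell V^4\le V^5/2+2\ell^2V^3$ and $\int\ell^2V^3d\Xi\le C\Pi N_3$, we find
$$
\int|w|V^4\,d\Xi\ge c\int V^5\,d\Xi-CN_3 .
$$
Let $\zeta_0$ be smooth with ${\bf 1}_{[-1,1]}\le\zeta_0\le{\bf 1}_{[-2,2]}$, and let $\zeta(v):=\zeta_0(v_1/(\alpha|v|))$ with $0<\alpha\le1/4$. Suppose $|v|\le|v_*|$. If $|v_1|>\alpha|v|$, then $V^3|v|^2\le8\alpha^{-2}v_1^2|v_*|^3$. Otherwise $\zeta=1$, and we apply Young's inequality to $V^3|v|^2=(V^5)^{1/2}(V|v|^4)^{1/2}$. We obtain, with constants independent of $\alpha$,
$$
\sum_s\langle Q_s^\eta,e^2\rangle\le-c\int V^5d\Xi+C\int V|v|^4\zeta\,d\Xi+C\alpha^{-2}N_3 .
$$
On the other hand, $|v'|\le CV$, and $\zeta(v')\ne0$ with $d\sigma$-probability at most $C\alpha V/|w|$. On the support of $\zeta$ the quantity \eqref{reflect} is at least $cV$. Hence
$$
\sum_s\langle Q_s^\eta,|v|^4\zeta\rangle\le C\alpha\int V^5d\Xi-c\int V|v|^4\zeta\,d\Xi .
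$$
We set $\psi_s:=m_s^2|v|^4+B|v|^4\zeta$, and choose first $B$ large and then $\alpha$ small. This gives
\begin{equation}\label{povzner}
\sum_s\langle Q_s^\eta,\psi_s\rangle\le-c\int V^5d\Xi+CN_3 .
\end{equation}

\smallskip\noindent{\sl Step 2. Moments in the mass variable.}
We have $\sum_s\int\psi_s\LL_sf_s\le C(\rho+N_4)-cN_6$. We claim that
$$
a\rho N_5\le C\Bigl(a\int V^5d\Xi+\eta N_6\Bigr).
$$
For the part $|v|>R$ of $N_5$, this follows from $a\rho\le\eta^{-1}=\eta R$. If the ball $|v|\le R$ carries at least half of the mass, the part $|v|\le R$ is controlled by the first term. If not, that part is smaller than the part $|v|>R$.

Let $Y:=\sum_s\int v_1\psi_sf_s$. The force contributes at most $CN_3$ to $Y'$. Interpolating $N_3$ and $N_4$ between $\rho$ and $N_5$, we get
$$
Y'\le-c\,a\rho N_5+C\rho,\qquad|Y|\le CN_5 .
$$
Since $\psi_s\ge0$ and the inflow data are bounded, $Y(-L)\le C$ and $Y(L)\ge-C$. We introduce the variable $z$ defined by $dz=a\rho\,dx$. By \eqref{rho2},
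$$
\rho=a\rho+a\eta\rho^2\le C(a\rho+d).
$$
We multiply the inequality for $Y'$ by $e^{-\beta|z-z_0|}$, with $\beta$ small, integrate and use \eqref{Dbound}. For every interval $J$ of $z$-length one, we obtain
\begin{equation}\label{zbound}
\int_JN_5\,dz+\int_J\rho\,dx\le C .
\end{equation}

\smallskip\noindent{\sl Step 3. A pointwise bound on the density.}
We claim that for each $\Lambda$ there are $C_\Lambda,\eta_\Lambda>0$ such that, for $\eta\le\eta_\Lambda$,
\begin{equation}\label{claim}
N_5(x)\le\Lambda\ \text{ and }\ D_\eta(x)\le\Lambda\rho(x)\quad\Longrightarrow\quad\rho(x)\le C_\Lambda .
\end{equation}
We may assume that $\rho\ge2\Lambda$, so that the unit ball carries half of the mass. By \eqref{reflect}, the left-hand side of \eqref{small} is at least $c\rho\int_{|v|\le1}|v_\perp|^2F$. Therefore $\int_{|v|\le1}|v|^2F\le C(1+\Lambda)$. For $\gamma<1$, the regions $|v|\le\gamma$ and $|v|\ge1/\gamma$ thus contribute at most $C(1+\Lambda)\gamma$ to $N_3$. But $N_3\ge c\,\EE\ge c$. Hence, for some $\gamma=\gamma(\Lambda)$, some species $s$ has mass at least $c_\Lambda$ in the shell $\gamma\le|v|\le1/\gamma$.

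Let $\gamma':=c_0\gamma$ with $c_0$ small. The mass outside the ball of radius $\gamma'$ is at most $\Lambda\gamma'^{-5}$. If $\rho$ is large, some species $r$ has mass at least $\rho/(2S)$ in that ball. Consider
$$
Z:=\{\gamma\le|v|\le1/\gamma,\ |v_*|\le\gamma',\ |v'|\ge\gamma',\ |v'_*|\ge\gamma'\}.
$$
Given the first two conditions, the last two hold with $d\sigma$-probability at least $1/2$. Consequently
$$
\int_Z|w|f_sf_{r*}\ge c_\Lambda\rho,\qquad\int_Z|w|f'_sf'_{r*}\le\frac2\gamma(\Lambda\gamma'^{-5})^2 .
$$
For small $\eta$ we have $\chi=1$ on $Z$. Then \eqref{DL} with $\lambda=\sqrt\rho$ gives $c_\Lambda\rho\le C_\Lambda\sqrt\rho+C\Lambda\rho/\log\rho$, which proves \eqref{claim}.

\smallskip\noindent{\sl Step 4. Conclusion.}
We have $\int(D_\eta/\rho)\,dz\le K_0$. By \eqref{zbound} and \eqref{claim}, the set $J\cap\{\rho>C_\Lambda\}$ has $z$-measure at most $C/\Lambda$. Since $dx\ge dz/\rho$, fixing one large $\Lambda$ shows that the $x$-length of $J$ is bounded below. So $I$ is covered by a bounded number of intervals $J$, and \eqref{moments} follows from $dx\le C\,dz$. Finally, we split according to whether $\eta\rho\le\sqrt\Lambda$ and use $\rho\,dx=(1+\eta\rho)\,dz$:
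$$
\int_{I\cap\{\rho>C_\Lambda\}}\rho\,dx\le C\,\frac{1+\sqrt\Lambda}\Lambda+\frac1{\sqrt\Lambda}\int_I\eta\rho^2dx\le\frac C{\sqrt\Lambda}.
$$
This proves \eqref{equi}.
\end{proof}

By \eqref{moments},
\begin{equation}\label{etaterms}
\eta\int_{-L}^L(\rho+N_4)\,dx\le C_\eps\sqrt\eta .
\end{equation}
This bounds the contribution of $\eta\LL_s$ to the balance of momentum and energy. The field does no net work, because the current vanishes. Hence
\begin{equation}\label{osc}
\sup_{x,y\in[-L,L]}|\Phi(x)-\Phi(y)|\le C_\eps\sqrt\eta .
\end{equation}
We come to the estimate of the electric stress. It is the only place where $\eps$ has to be small.

\begin{prop}\label{prop:field}
There is $\eps_0>0$ such that, for $\eps\le\eps_0$ and $\eta$ small depending on $\eps$, every admissible solution satisfies $\eps E^2/2<K$ on $[-L,L]$, and $A<A_*$.
\end{prop}

\begin{proof}
Here $C$ does not depend on $\eps$, and $o(1)$ denotes terms controlled by \eqref{etaterms}. Let $J=(x_1,x_2)$ be a component of $\{x\in(-L,L):\eps E^2>2\}$. We assume that $E>0$ on $J$, the other case being symmetric. Since $E(-L)=0$, we have $\eps E(x_1)^2=2$. Together with \eqref{Dbound}, this gives
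\begin{equation}\label{ends}
\Pi(x_1)\le P^-+2,\qquad\Pi(x_2)\le P^-+1+K_0 .
\end{equation}
We introduce the finite quantities
$$
X:=\int_JE\rho\,dx,\quad Y:=\int_Ja\int|w|^2d\Xi\,dx,\quad Z:=\int_Ja\int|w|(|v_1|+|v_{*1}|)\,d\Xi\,dx .
$$
On $J$ we have $E\ge\eps^{-1/2}$, so the Cauchy--Schwarz inequality yields
\begin{equation}\label{fric}
Z\le C\Bigl(Y\int_J\rho\,\Pi\,dx\Bigr)^{1/2}\le C\eps^{1/4}(XY)^{1/2}.
\end{equation}
The $d\sigma$-average of $v_1'-v_1$ is $-m_rw_1/(m_s+m_r)$. The momentum balance of each species therefore reads
\begin{equation}\label{partial}
\Pi_s'=q_sE\rho_s+\omega_s,\qquad\sum_s\int_J|\omega_s|\le CZ+o(1).
\end{equation}
We multiply by the sign of $q_s$, sum and integrate. As $\Pi$ is bounded and no charge vanishes, $X\le C(1+Z)$.

Next we test the equations with $m_s|v_1|$. The corresponding flux is bounded by $\Pi$, and the force contributes at most $CX$. The Laplacian in $\LL_s$ contributes a nonnegative term, and the rest of $\LL_s$ contributes $o(1)$. Since $\int|v_1'|\,d\sigma\ge c|w|$, the collisions contribute at least $cY-CZ$. Thus $Y\le C(1+X+Z)$.

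With \eqref{fric} we get $X+Y\le C+C\eps^{1/4}(X+Y)$. For small $\eps_0$ this gives $X+Y\le C$, and then $Z\le C\eps^{1/4}$. Decreasing $\eps_0$ and then $\eta$, we may assume that $\sum_s\int_J|\omega_s|\le1$. By \eqref{partial}, for $x\in\bar J$,
\begin{equation}\label{monot}
\sum_{q_s>0}\Pi_s(x)\le\Pi(x_2)+1,\qquad\sum_{q_s<0}\Pi_s(x)\le\Pi(x_1)+1 .
\end{equation}
Hence $\eps E^2/2=\Pi-P\le2P^-+K_0+5<K$ on $\bar J$, which proves the first assertion.

If $\eps E(L)^2\le2$, then $\Pi(L)\le P^-+2$. Otherwise $L$ is the right end of a component $J$, and \eqref{ends}, \eqref{monot} give $\Pi_s(L)\le P^-+3$ for the species of one sign. In both cases, the inflow condition at $L$ and \eqref{Astar} imply $A<A_*$.
\end{proof}

\section{Distributions with bounded entropy production}\label{sec:point}

In this section there is no space variable. For nonnegative measures $g,h$, let $Q^+(g,h)$ be the image of $|w|\,g(dv)h(dv_*)\,d\sigma$ under the map $v'$ associated with two equal masses. Every component of $v'$ is uniformly distributed on an interval of length $|w|$. So all the one-dimensional marginals of $Q^+(g,h)$ have densities bounded by $g(\R^3)h(\R^3)$. Moreover, if all the one-dimensional marginals of $h$ have densities bounded by $B$, then
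\begin{equation}\label{carleman}
Q^+(g,h)\le CB\;g*|\cdot|^{-1}.
\end{equation}
To see this, write $v'=v+t\omega$ with $\omega\in\mathbb S^2$ and $t=(v_*-v)\cdot\omega$. The measure $|w|\,d\sigma$ becomes $2|t|\,d\omega$, and $|t|\,dt\,d\omega$ is a multiple of $|v'-v|^{-1}dv'$.

We also use the following form of the regularity theorem for the gain term \cite{Lio,BD}: if the functions $g$ are uniformly bounded and supported in a fixed ball, then the functions $Q^+(g,g)$ are bounded in $H^1(\R^3)$.

\begin{lem}\label{lem:point}
Let $\eta_n\to0$ and let $g^n=(g^n_s)$ be nonnegative functions such that
$$
\int g_s^n\ge c,\qquad\int\vv^5g_s^n\le C,\qquad D_{\eta_n}(g^n)\le C,
$$
and such that $g_s^n\to\mu_s$ narrowly.
\begin{itemize}
\item[(i)] Either all the $\mu_s$ are concentrated at one and the same point, or all of them are absolutely continuous with support $\R^3$.
\item[(ii)] In the second case, assume also that $D_{\eta_n}(g^n)\to0$. Then the $\mu_s$ are Gaussians with a common mean velocity and temperature, $g_s^n\to\mu_s$ in $L^1(\vv^3dv)$, and
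$$
\int_{|v|\le\eta_n^{-2}}\vv\,|g_s^n\log g_s^n-\mu_s\log\mu_s|\,dv\to0 .
$$
\end{itemize}
\end{lem}

\begin{proof}
{\sl Step 1. Proof of (i).}
Let $\Gamma_{sr}:=|w|\,\mu_s(dv)\mu_r(dv_*)\,d\sigma$. We integrate \eqref{DL} against continuous functions with values in $[0,1]$ and compact support in $\{w\ne0\}$, and pass to the limit. For every Borel set $Z$ and every $\lambda>1$, this gives
$$
\Gamma_{sr}(Z)\le\lambda\,\Gamma_{sr}(TZ)+C/\log\lambda .
$$
So $\Gamma_{sr}$ and its image under $T$ have the same null sets. The $v$-marginal of this image is a superposition of uniform measures on spheres, and has no atoms. If $\mu_s$ is concentrated at a point, it follows that $\Gamma_{sr}=0$ for every $r$. All the $\mu_r$ are then concentrated at that point.

Otherwise $\mu_s*|\cdot|>0$, and $\mu_s$ has the same null sets as $h:=Q^+(\mu_s,\mu_s)$. Then $h\ll Q^+(\mu_s,h)$, which is absolutely continuous by \eqref{carleman}. Hence so is $\mu_s$. If the support of $\mu_s$ contains two points, it contains the sphere which has them as a diameter. If it contains a sphere of radius $t$, the same property shows that it contains the concentric ball of radius $\sqrt2\,t$. The support is therefore $\R^3$.

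\smallskip\noindent{\sl Step 2. Strong convergence.}
We write $g:=g_s^n$, $h:=Q^+(g,g)$ and $\nu:=g*|\cdot|$. The functions $\nu$ converge locally uniformly, and $\nu\ge c\vv$ for large $n$. Moreover
$$
\|h-\nu g\|_{L^1}\le\iiint|w|\,|g'g'_*-gg_*|\to0 .
$$
Here we use the Cauchy--Schwarz inequality and $D_{\eta_n}\to0$ where $\chi=1$, and the moment bound where $\chi=0$. Thus $g-h/\nu\to0$ in $L^1(\vv dv)$, and $h-Q^+(g,h/\nu)\to0$ in $L^1$. By \eqref{carleman}, $Q^+(g,h/\nu)$ is bounded in $L^2_{\rm loc}$. So the sequences $h$ and $g$ are equi-integrable.

It follows that $\min(g,\Lambda){\bf 1}_{|v|\le\Lambda}$ approximates $g$ in $L^1(\vv dv)$ as $\Lambda\to\infty$, uniformly in $n$. By the regularity theorem, $h$ is relatively compact in $L^1$. Hence $g\to\mu_s$ in $L^1$, and also in $L^1(\vv^3dv)$ by the moment bound. Fatou's lemma gives $\mu'_s\mu'_{r*}=\mu_s\mu_{r*}$ a.e., for all $s,r$. The form of $\mu$ follows from the classical description of the collision invariants of a mixture.

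\smallskip\noindent{\sl Step 3. Convergence of the entropy.}
For some $c_0>0$ and large $n$, the set $G:=\{|v_*|\le1,\ g(v_*)\ge c_0\}$ has measure at least $1$. Fix $v$, and equip $G\times\mathbb S^2$ with the measure $|w|\,dv_*d\sigma$, whose total mass is at least $c\vv$. We apply \eqref{carleman} to $\delta_v$ and ${\bf 1}_G$, and use the symmetry $\sigma\mapsto-\sigma$. The set where $g'>\lambda$ or $g'_*>\lambda$ then has measure at most
$$
C\int_{\{g>\lambda\}}\frac{dv'}{|v'-v|}\le C\lambda^{-2/3}.
$$
We fix $\lambda$ so that this is less than half of the total mass. On the remaining set, $gg_*\ge c_0g(v)$ and $g'g'_*\le\lambda^2$. For a large fixed $\Lambda$, we deduce
$$
\int_{\{|v|\le\eta_n^{-2},\ g\ge\Lambda\}}\vv\,g\log g\le CD_{\eta_n}(g^n)\to0 .
$$
Where $g\le\Lambda$ we have $|g\log g|\le C(\vv^2g+e^{-|v|^2/2})$, and Vitali's theorem concludes the proof.
\end{proof}

\section{Definition of solution and stability result}\label{sec:stab}

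\begin{definition}\label{def:sol}
A pair $(f,E)$ is a solution of \eqref{VPB} on an open interval $I$ if the following holds. The $f_s$ are nonnegative functions, and $\rho$, $N_5$ and $\iint|w|\min(1,|w|)FF_*$ belong to $L^1_{\rm loc}(I)$. The field $E\in W^{1,1}_{\rm loc}(I)$ solves the Poisson equation. For all $s$ and all $\psi\in C^1_c(I\times\R^3)$,
\begin{equation}\label{weak}
\iint f_s\Bigl(v_1\partial_x\psi+\frac{q_s}{m_s}E\,\partial_{v_1}\psi\Bigr)dv\,dx+\int\langle Q_s(f),\psi\rangle\,dx=0 .
\end{equation}
\end{definition}

The last term is defined by \eqref{weakQ}. It converges absolutely, because $|\psi(v')-\psi(v)|\le C\min(1,|w|)$.

In the rest of this section $\eps$ is fixed, $\eta_n\to0$, and $(f^n,E_n)$ are translates in $x$ of admissible solutions with parameter $\eta_n$. They are all defined on a bounded open interval $I$.

\begin{theo}\label{theo:stab}
There are a subsequence and a solution $(f,E)$ of \eqref{VPB} on $I$, with constant flux, such that $E_n\to E$ and $\Phi_n\to\Phi$ uniformly, and
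\begin{equation}\label{averages}
\int f_s^n\varphi\,dv\to\int f_s\varphi\,dv\quad\text{in }L^1(I)
\end{equation}
for every continuous $\varphi$ with $|\varphi|\le C\vv^4$. For a.e. $x$, $f_s^n(x,\cdot)\to f_s(x,\cdot)$ narrowly.
\end{theo}

\begin{proof}
{\sl Step 1. No concentration on $v_1=0$.}
We claim that
\begin{equation}\label{noconc}
\lim_{\gamma\to0}\limsup_n\int_I\int_{|v_1|\le\gamma}F^n\,dv\,dx=0 .
\end{equation}
By \eqref{Dbound}, \eqref{moments} and \eqref{equi}, it suffices to consider the points where $\rho^n+N_5^n+d_n\le\Lambda$, for a fixed $\Lambda$. If the claim failed there, we would find such points $x_n$ for which a narrow limit of $f^n(x_n,\cdot)$ charges the plane $v_1=0$. By Lemma~\ref{lem:point}(i), this limit would be concentrated at one point of that plane. This is impossible, since $j_s^n\ge j_s^-/2$.

\smallskip\noindent{\sl Step 2. Convergence of the averages.}
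Let $\varphi\in C_c^\infty(\{v_1\ne0\})$. Testing \eqref{trunc} with $\varphi/v_1$ and using \eqref{small}, we see that $\int f_s^n\varphi$ is bounded in $W^{1,1}(I)$. It is thus relatively compact in $L^1(I)$. By \eqref{noconc}, \eqref{moments} and a diagonal extraction, $\int f_s^n\varphi$ converges in $L^1(I)$ for every continuous $\varphi=O(\vv^4)$. After a further extraction, for a.e. $x$ the functions $f_s^n(x,\cdot)$ have bounded fourth moments and converge narrowly to measures $\mu_s(x)$. These measures give the limits in \eqref{averages}.

The fields are bounded, and they are equicontinuous by \eqref{equi}. We may assume that they converge uniformly. By \eqref{osc}, the fluxes converge uniformly to a constant $\Phi$ with $|\Phi-\Phi^-|\le\delta$.

\smallskip\noindent{\sl Step 3. The limit equation.}
Let $\psi$ be a smooth test function. The kernel $|w|\int(\psi(v')-\psi(v))\,d\sigma$ is continuous and grows at most linearly. Hence $a_n\langle Q_s^{\eta_n}(f^n),\psi\rangle\to\langle Q_s(\mu),\psi\rangle$ for a.e. $x$. By \eqref{small}, these functions of $x$ are bounded by $C(\lambda\rho^n+d_n/\log\lambda)$ for every $\lambda>1$. They are therefore equi-integrable, and converge in $L^1(I)$. The terms $\eta_n\LL_s$ vanish in the limit. So $\mu$ satisfies \eqref{weak}, and the integrability conditions follow from Fatou's lemma.

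\smallskip\noindent{\sl Step 4. The limit is a function.}
For a.e. $x$, $\liminf_n(N_5^n+d_n)(x)<\infty$, so Lemma~\ref{lem:point}(i) applies to $\mu(x)$. We call $x$ \emph{cold} if the first alternative holds. By evenness in $v_\perp$, we then have $\mu_s(x)=\rho_s(x)\delta_{u(x)e_1}$ with $u(x)>0$.

Suppose that a.e. point is cold. Then $2\EE=u^2\sum m_sj_s$, so $u$ and the $\rho_s$ are constant. The collision term vanishes, and \eqref{weak} forces $E=0$. Hence $P^2=2\EE\sum m_sj_s$, which contradicts property (a) of $\delta$. So the points which are not cold form a set of positive measure.

Fix $s$, let $\phi'=-E$, and set
$$
\psi(x,v):=\zeta\Bigl(\frac{m_s}2v_1^2+q_s\phi(x),v_\perp\Bigr){\bf 1}_{v_1>0}.
$$
Here $\zeta\ge0$ is smooth, nonzero and compactly supported in $(e_0,\infty)\times(\R^2\setminus\{0\})$, and $e_0$ is so large that $v_1\ge1$ on the support of $\psi$. This function is $C^1$ and is annihilated by the transport operator. The function $G:=\int v_1\psi\,d\mu_s$ thus has an absolutely continuous representative, and
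$$
G'=\langle Q_s(\mu),\psi\rangle\ge-C(\rho+N_1)\,G .
$$
It is positive at a.e. point which is not cold, and zero at a.e. cold point. By Gronwall's lemma, once positive it stays positive to the right. The same argument with $v_1<0$ propagates positivity to the left. So the cold set is negligible, and $\mu_s(x)=f_s(x,v)\,dv$.
\end{proof}

\begin{cor}\label{cor:window}
Assume in addition that $\int_Id_n\to0$. Then $f$ is a constant Maxwellian $M$ and $E=0$. Along a subsequence, $f^n\to M$ in $L^1(I\times\R^3;\vv^3dv\,dx)$ and $\HH_n\to\HH(M)$ uniformly on $I$.
\end{cor}

\begin{proof}
We may assume that $d_n\to0$ a.e. For a.e. $x$, Lemma~\ref{lem:point}(ii) applies along any subsequence on which $N_5^n(x)$ is bounded, and there is such a subsequence. So $f(x,\cdot)$ is a Maxwellian, with parameters $\rho_s(x),u(x),\theta(x)$, and the collision term vanishes. By \eqref{weak}, $\int v_1|v_\perp|^2f_s=2j_s\theta/m_s$ is constant, so $\theta$ is constant. Since $2\EE=\sum j_s(m_su^2+5\theta)$, so are $u$ and $\rho_s=j_s/u$. Then \eqref{weak} gives $E=0$.

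For each $\Lambda$, the lemma shows that ${\bf 1}_{N_5^n\le\Lambda}\|f^n-M\|_{L^1(\vv^3dv)}\to0$ a.e. on $I$. So these norms tend to zero in measure. They are equi-integrable by \eqref{averages}, which gives the strong convergence.

Finally, fix one point $x$ and one subsequence as above. The lemma gives the convergence of the part $|v|\le\eta_n^{-2}$ of $\HH_n(x)$. For $|v|>\eta_n^{-2}$ and large $n$, we have $c_s[f_s^n]M_s^-\le1/2$ and $\eta_n\vv^2\ge|v|$. The last term in $d_n$ thus gives
$$
\int_{|v|>\eta_n^{-2}}|v|\,f_s^n\log_+f_s^n\le2d_n(x)\to0 .
$$
The rest of the tail is controlled by $N_5^n(x)$. Hence $\HH_n(x)\to\HH(M)$. The oscillation of $\HH_n$ on $I$ equals $\int_Id_n$, so the convergence is uniform.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}\label{sec:proof}

\subsection{The linear problem}\label{sec:linear}
We fix $\eta$ and $s$, and write $M:=M_s^-$ and $I:=(-L,L)$. We take $H:=L^2(M^{-1}dv)$ as pivot space, and set
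$$
\VV:=\{f:\ f/M\in H^1(Mdv)\},\qquad\WW_s:=\{f\in L^2(I;\VV):\ v_1\partial_xf\in L^2(I;\VV')\}.
$$
In terms of $g=f/\sqrt M$, the norm of $\VV$ is equivalent to $\|\nabla g\|_{L^2}+\|\vv g\|_{L^2}$. We denote by $\WW$ the subspace of $\prod_s\WW_s$ made of the functions which are even in $v_\perp$. The trace statement below is that of Baouendi and Grisvard \cite{BG}. We recall their argument, which acts on $v_1$ only.

\begin{lem}\label{lem:linear}
The space $\WW_s$ embeds continuously in $C(\bar I;L^2(|v_1|M^{-1}dv))$ and compactly in $L^2(I;H)$. For $G\in L^2(I;\VV')$ and inflow data in $L^2(|v_1|M^{-1}dv)$, the equation
\begin{equation}\label{linear}
v_1\partial_xf-\eta\LL_sf+f=G
\end{equation}
has a unique solution in $\WW_s$, which depends continuously on the data.
\end{lem}

\begin{proof}
By dilation and convolution in $x$, the space $C^\infty(\bar I;\VV)$ is dense in $\WW_s$. For such functions, differentiating in $x$ gives
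$$
\sup_x\Bigl|\int v_1g^2\,dv\Bigr|\le C\|f\|_{\WW_s}^2 .
$$
We omit the variable $v_\perp$. Define $\tilde g:=g$ for $v_1>0$, and $\tilde g(v_1):=\frac15g(-v_1/2)+\frac45g(-2v_1)$ for $v_1<0$. Then
$$
\int v_1\tilde g\,\varphi=\int_{v_1>0}v_1g\,\Bigl[\varphi(v_1)-\frac45\varphi(-2v_1)-\frac15\varphi(-v_1/2)\Bigr],
$$
and the bracket vanishes at $v_1=0$. So $g\mapsto\tilde g$ is bounded for the norm of $\WW_s$. In $L^2(|v_1|dv)$, the norm of $\tilde g$ on $v_1<0$ is at most $4/5$ times that of $g$ on $v_1>0$. Hence
$$
\frac9{25}\int_{v_1>0}v_1g^2\le\int v_1\tilde g^2\le C\|f\|_{\WW_s}^2 .
$$
The half-space $v_1<0$ is treated in the same way. The first embedding and the Green formula follow by density.

For $\varphi\in C_c^\infty(\{v_1\ne0\})$, the map $f\mapsto\int g\varphi$ is bounded from $\WW_s$ to $H^1(I)$. These functions $\varphi$ are dense in $L^2$, and $\VV$ is compactly embedded in $H$. The second embedding follows.

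Finally, $1-\eta\LL_s$ is bounded and coercive on $\VV$. The theorem of J.-L.~Lions gives existence, and the Green formula gives uniqueness and the estimate.
\end{proof}

By the same density argument, $\frac d{dx}\int v_1\beta(f/M)M=\langle v_1\partial_xf,\beta'(f/M)\rangle$ whenever $\beta'$ is Lipschitz and piecewise $C^1$. All the test functions of Section~\ref{sec:apriori} belong to $H^1(Mdv)$, except the logarithm. For that one, we take $\beta'(h)=\log(h+t)$ and let $t\downarrow0$. The gain terms and the diffusion term converge monotonically, and the other terms by dominated convergence. This justifies the computations of Section~\ref{sec:apriori}.

\subsection{The truncated problem}
From now on $\eps\le\eps_0$ is fixed. For $f\in\WW$ we set $E[f](x):=\eps^{-1}\int_{-L}^x\sum q_s\rho_s$. Let $\OO$ be the set of $(f,b)\in\WW\times\R$ such that
\begin{equation}\label{O}
\max_{[-L,L]}|\Phi-\Phi^-|<\delta,\qquad\max_{[-L,L]}\frac\eps2E^2<K,\qquad\max_{-L+1\le y\le0}\Bigl|\int_{y-1}^y\rho\,dx-\rho^-\Bigr|<\delta .
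\end{equation}
It is open by Lemma~\ref{lem:linear}, and it contains $(M^-,0)$.

\begin{prop}\label{prop:degree}
For small $\eta$, there is $A\in[1,A_*]$ for which \eqref{trunc} has a nonnegative solution $(f,b)\in\partial\OO$.
\end{prop}

\begin{proof}
{\sl Step 1. A compact homotopy.}
For $t\in[0,A_*]$ we set $\tau:=\min(t,1)$ and $A:=\max(t,1)$. Given $(f,b)$, let $\tilde f_s$ solve \eqref{linear} with the inflow data of \eqref{trunc} and the source
$$
G_s:=f_s+\tau\Bigl(a[f_+]\,Q_s^\eta(f_+)-\frac{q_s}{m_s}E[f]\,\partial_{v_1}(f_s)_+\Bigr).
$$
We define
$$
\TT_t(f,b):=\Bigl(\tilde f,\ b+\frac1{2L}\int_{-L}^L\sum_sq_sj_s\,dx\Bigr).
$$
The mean of $|\varphi|$ over a sphere of radius $\ell$ is at most $C\ell^{-1/2}\|\varphi\|_{H^1}$, and $\chi$ has compact support. So $Q^\eta_s$ is a continuous quadratic map from $\prod H$ to $\VV'$, with $\|Q_s^\eta(f_+)\|_{\VV'}\le C_\eta\,\rho[f_+]\,\|f\|_H$. Thanks to the factor $a$, the map $f\mapsto G$ is continuous from $L^2(I;H)$ to $L^2(I;\VV')$. By Lemma~\ref{lem:linear}, $\TT_t$ is a completely continuous homotopy on $\WW\times\R$.

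\smallskip\noindent{\sl Step 2. The fixed points.}
At a fixed point, let $h$ be the negative part of $f_s/M_s^-$. On $\{h>0\}$ the force term vanishes and the collision term is nonnegative. By the Cauchy--Schwarz inequality, the relaxation part of $\LL_s$ has a good sign. So
$$
\frac d{dx}\int v_1h^2M_s^-\le-2\eta\int|\nabla_vh|^2M_s^- .
$$
The integral on the left is nonpositive at $-L$ and nonnegative at $L$. It therefore vanishes identically, and $h$ does not depend on $v$. As $j_s^->0$, we get $h=0$. Thus fixed points are nonnegative, and they solve \eqref{trunc} with the force and the collisions multiplied by $\tau$.

Let $t\le1$. Proposition~\ref{prop:entropy} holds with a factor $\tau$ in front of $\eps E^2$ and $D_\eta$, and gives $\HH(-L)\le0\le\HH(L)$. Hence $b=0$ and $d=0$. So $f_s/M_s^-$ depends only on $x$. It is constant because $j_s$ is, and the boundary condition gives $f=M^-$. Thus $(M^-,0)$ is the only fixed point.

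Let $t\ge1$. Fixed points in $\bar\OO$ are admissible solutions, so $b$, $\|E\|_{L^\infty}$ and $\|f\|_{L^1}$ are bounded. Lemma~\ref{lem:linear} gives $\|f\|_\WW\le C_\eta(1+\|f\|_{L^2(I;H)})$. By the compact embedding and Ehrling's lemma, $\|f\|_\WW$ is bounded. By Proposition~\ref{prop:field}, there is no fixed point in $\bar\OO$ when $t=A_*$.

\smallskip\noindent{\sl Step 3. The degree.}
The map $\TT_0$ is smooth. Let $((h_sM_s^-)_s,\beta)$ be a fixed point of its derivative at $(M^-,0)$. Then $v_1\partial_x(h_sM_s^-)=\eta\LL_s(h_sM_s^-)$, with inflow data $h_s=-q_s\beta$ at $-L$ and $h_s=0$ at $L$, and the current vanishes. The function $\sum_s\int v_1h_s^2M_s^-$ is nonincreasing, and it is nonnegative at $L$. At $-L$ it equals
$$
\sum_s\int v_1(h_s+q_s\beta)^2M_s^--\beta^2\sum_sq_s^2j_s^-\le-\beta^2\sum_sq_s^2j_s^- .
$$
So $\beta=0$, and $h=0$ as in Step 2. By the Leray--Schauder index formula \cite{Dei}, the degree of ${\rm Id}-\TT_0$ on the intersection of $\OO$ with a large ball is $\pm1$. The degree of ${\rm Id}-\TT_{A_*}$ on the same set is $0$. By homotopy invariance, some $\TT_t$ has a fixed point on $\partial\OO$, and $t>1$ by Step 2.
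\end{proof}

\subsection{Locating the shock and passing to the limit}
We take $\eta_n\to0$ and the solutions $(f^n,E_n)$ on $(-L_n,L_n)$ given by Proposition~\ref{prop:degree}. They are admissible. We extract subsequences without changing notation.

\smallskip\noindent{\sl Step 1. The upstream state.}
By \eqref{Dbound}, there are unit intervals in $[-L_n/2,0]$ on which the integral of $d_n$ tends to zero. By Corollary~\ref{cor:window}, the solutions converge on them to a Maxwellian $M$. It satisfies $|\Phi-\Phi^-|\le\delta$, $|\rho-\rho^-|\le\delta$ and $\HH(M)\le0$. By property (b) of $\delta$, $M=M^-$. Using \eqref{osc} and the monotonicity of $\HH_n\le0$, we deduce
\begin{equation}\label{upstream}
\max_{[-L_n,L_n]}|\Phi_n-\Phi^-|\to0,\qquad\int_{-L_n}^{-L_n/2}d_n\,dx\to0 .
\end{equation}
From now on, any Maxwellian produced by Corollary~\ref{cor:window} is therefore $M^-$ or $M^+$.

\smallskip\noindent{\sl Step 2. The position of the shock.}
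By \eqref{upstream} and Proposition~\ref{prop:field}, the first two inequalities in \eqref{O} are strict for large $n$. Since the solution lies on $\partial\OO$, there is $x_n\in[-L_n+1,0]$ such that
$$
\Bigl|\int_{x_n-1}^{x_n}\rho^n\,dx-\rho^-\Bigr|=\delta .
$$
Neither $M^-$ nor $M^+$ satisfies this equality. So Corollary~\ref{cor:window} gives
\begin{equation}\label{nontrivial}
\liminf_n\int_{x_n-1}^{x_n}d_n\,dx>0 .
\end{equation}
By \eqref{upstream}, $x_n\ge-L_n/2$ for large $n$. We translate the solutions by $x_n$. Their domains then exhaust $\R$. Theorem~\ref{theo:stab} and a diagonal extraction give a solution $(f,E)$ on $\R$ with $\Phi\equiv\Phi^-$, $\eps E^2\le2K$ and
\begin{equation}\label{left}
\Bigl|\int_{y-1}^y\rho\,dx-\rho^-\Bigr|\le\delta\quad\text{for all }y\le0 .
\end{equation}
By Helly's theorem, we may assume that the translated functions $\HH_n$ converge pointwise to a bounded nonincreasing function $h$. By \eqref{nontrivial}, $h$ is not constant.

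\smallskip\noindent{\sl Step 3. The limits at infinity.}
The Maxwellians $M^\pm$ have the same fluxes, and $\log M_s^-$ is a combination of collision invariants. So \eqref{RH} gives
$$
\HH(M^+)=-\Bigl(\sum_sj_s^-\Bigr)\log\frac{(\theta^+)^{3/2}\rho^-}{(\theta^-)^{3/2}\rho^+}<0=\HH(M^-).
$$
Let $y_k\to+\infty$ or $y_k\to-\infty$, and denote by $\|\cdot\|_k$ the norm of $L^1((y_k-1,y_k)\times\R^3;\vv^3dv\,dx)$. This norm is lower semicontinuous under the convergence \eqref{averages}. We can thus choose $n_k\to\infty$ such that
\begin{gather*}
\int_{y_k-1}^{y_k}d_{n_k}\le h(y_k-1)-h(y_k)+\frac1k,\qquad|\HH_{n_k}(y_k)-h(y_k)|+|E_{n_k}(y_k)-E(y_k)|\le\frac1k,\\
\|f-M\|_k\le\|f^{n_k}-M\|_k+\frac1k\quad\text{for both }M=M^-\text{ and }M=M^+ .
\end{gather*}
The first quantity tends to zero. By Corollary~\ref{cor:window}, there are a subsequence and $M\in\{M^-,M^+\}$ such that $\|f-M\|_k\to0$, $E(y_k)\to0$ and $h(y_k)\to\HH(M)$. Since $\HH(M^+)\ne\HH(M^-)$, the Maxwellian $M$ is determined by the limit of $h$ at the corresponding end. So the convergence holds without extraction.

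At $-\infty$, \eqref{left} and $\delta<\rho^+-\rho^-$ force $M=M^-$, hence $h(-\infty)=0$. As $h$ is nonincreasing and not constant, $h(+\infty)<0$. The limit at $+\infty$ is therefore $M^+$. This proves \eqref{limits} and Theorem~\ref{theo:main}. \qed

\end{document}
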